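\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\St}{\mathbb S}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\D}{\mathcal D}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sw}{\mathsf w}
\newcommand{\sy}{\mathsf y}
\newcommand{\sr}{\mathsf r}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\title{Coexistence of logarithmic and KPZ fluctuations in the six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ferroelectric six-vertex model with the boundary weights introduced by Dimitrov, who conjectured that it contains both a liquid region and a KPZ region. We prove this at the level of one-point laws, for all values of the parameters. In one macroscopic open set the height function is asymptotically Gaussian with variance $\mathcal Z^2\log M/2\pi^2$, where $M$ is the size of the system and $\mathcal Z>1$ is a position-dependent dressed charge. In another macroscopic open set it has GUE Tracy--Widom fluctuations of order $M^{1/3}$. We also find the limit shape in both sets.

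The Gaussian limit comes from an exact formula that writes the generating function of the height as a Gaussian average of determinants. The Tracy--Widom limit comes from an exactly solvable minorant of the measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Section \ref{S11} describes the background, and Section \ref{S12} contains the model and the theorems.

\subsection{Preface}\label{S11}
The ferroelectric six-vertex model is expected to have two kinds of non-frozen states, see \cite{A2}. In KPZ states the height function has fluctuations with exponent $1/3$, as was proved for the stochastic six-vertex model in \cite{BCG}. In liquid states the fluctuations should be Gaussian, with logarithmic variance.

Building on \cite{BP}, Dimitrov \cite{D} studied a deformation of the stochastic model and found the GUE-corners process at one of its turning points. On the basis of this result and of simulations he conjectured, following a suggestion of Borodin and Toninelli, that both kinds of states occur in this one model. In a system of size $M$ the height variance should be of order $\log M$ in one region and of order $M^{2/3}$ in another. Dimitrov and Rychnovsky \cite{DR} treated the second turning point and proposed the proof of this phase diagram as a long-term program. The theorems of \cite{D,DR} concern finitely many lattice lines next to the boundary. In the present paper we reach the bulk and establish both types of behavior.

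The liquid region is the harder one. Away from free fermions, Gaussian free field limits are known for weakly interacting translation-invariant states \cite{GMT}, and at zero slope in the disordered phase \cite{DKLM,ADHLM,OA}. For curved profiles there is recent work on arctic curves \cite{A3,MV}, their fluctuations \cite{L} and limit shapes \cite{Bu,BO}. In the interior of a curved liquid region, Granet, Budzynski, Dubail and Jacobsen \cite{GBDJ} predicted a Gaussian field whose coupling constant depends on the position through the Bethe ansatz. We know of no earlier proof of a bulk central limit theorem of this kind for generic six-vertex weights.

\subsection{Problem statement and main results}\label{S12}
Fix $1<s<u<w$, and put $q=s^{-2}$, $v=1/w$, $\iota=\sqrt{-1}$ and
$$f(a,b)=\frac{a-qb}{a-b},\qquad \phi(z)=\frac1{f(z,s)}.$$
We consider up-right paths that share no edges. A horizontal line with parameter $a$ and a vertical line with parameter $b<a$ meet in a {\em stochastic vertex}. There, a lone path from the left goes straight with probability $1/f(a,b)$, a lone path from below goes straight with probability $q/f(a,b)$, and otherwise the path turns. The columns $1,2,\dots$ have parameter $s$. The stochastic six-vertex measure $\St_\bu$ has rows with parameters $\bu=(u_1,\dots,u_N)$. A path enters each row from the left, and none enters from below. We write $\lambda^y=(\lambda^y_1>\dots>\lambda^y_y)$ for the positions of the paths just above row $y$.

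Given $\lambda=(\lambda_1>\dots>\lambda_N\ge1)$, take $M$ further rows with parameter $w$. Let a path enter each of them from the left, and let paths enter from below at $\lambda$. For any $L\ge\lambda_1$ set
\begin{equation}\label{psi}
\psi(\lambda)=\phi(w)^{-ML}\cdot\mathrm{Prob}(\text{all $M$ rows are occupied just after column }L).
\end{equation}
This does not depend on $L$. The measure of \cite{D} is
$$d\PP^{N,M}_{u,v}=f(w,u)^{-NM}\,\psi(\lambda^N)\,d\St_{(u,\dots,u)},$$
as we check in Section \ref{S21}. These probability measures are consistent in $N$ by \cite[Section 2.3]{D}, so we simply write $\PP$ and $\E$. The {\em height function} is $h(x,y)=\#\{i:\lambda^y_i>x\}$, and $(X,Y)=(x/M,y/M)$ are the macroscopic coordinates.

We begin with the liquid region. Define positive constants by
$$\mathsf a=\frac{w(u-s)(u-qs)}{s(w-u)(w-qu)},\quad \mathsf b^2=\frac{d^2}{dz^2}\log\big[f(w,z)f(z,s)^{\mathsf a}\big]\Big|_{z=u},\quad \mathsf d=\frac{\mathsf b(u-s)(u-qs)}{(1-q)s}.$$
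For $z_*$ in the upper half-plane near $u$ let
$$(\mathsf Kg)(z)=\frac1{2\pi\iota}\int_{\bar z_*}^{z_*}\frac{(1-q^2)z}{(z-qz')(z'-qz)}\,g(z')\,dz',$$
where the path stays near $u$ and passes to its right. For small $Y$ and $|X-\mathsf a|\le\xi_0\mathsf d\sqrt Y$ with $\xi_0<2$, Lemma \ref{dress} constructs a solution $(\rho,z_*)$ of
\begin{equation}\label{bethe}
\rho=z\frac d{dz}\log\big[f(w,z)f(z,s)^Xf(z,u)^{-Y}\big]+\mathsf K\rho,\qquad \rho(z_*)=0.
\end{equation}
Let $Z$ solve $Z=1+\mathsf KZ$, and put
$$\fh=\frac1{2\pi\iota}\int_{\bar z_*}^{z_*}\rho(z)\frac{dz}z,\qquad \mathcal Z=Z(z_*).$$
On the arc $|z|=|z_*|$ the kernel of $\mathsf K$ is the Poisson kernel, which is positive and even. Hence $\mathcal Z=Z(\bar z_*)>1$.

\begin{theorem}\label{T1}
Fix $\xi_0\in(0,2)$. There is $\epsilon>0$ such that the following holds on
$$\mathcal L=\{(X,Y):0<Y<\epsilon,\ |X-\mathsf a|<\xi_0\mathsf d\sqrt Y\}.$$
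For every $t\in\mathbb R$,
$$\E\exp\Big(t\,\frac{h(x,y)-M\fh}{\sqrt{\log y}}\Big)=\exp\Big(\frac{\mathcal Z^2t^2}{4\pi^2}\Big)+o(1)\quad\text{as }y\to\infty,$$
uniformly over $x$ and $M$ with $(X,Y)\in\mathcal L$. In particular, if $M\to\infty$ and $(X,Y)$ tends to a point of $\mathcal L$, then $h(x,y)$ is asymptotically Gaussian and
$$\operatorname{Var}h(x,y)\sim\frac{\mathcal Z^2}{2\pi^2}\log M.$$
\end{theorem}

\begin{remark}
The counting function of the GUE corresponds to $\mathcal Z=1$, see \cite{G}. Here $\mathcal Z=1+\frac{1+q}{1-q}\cdot\frac{\arg z_*}\pi+O(Y)$, and $\arg z_*$ is of order $\sqrt Y$. Thus the GUE constant persists at all distances $o(M)$ from the boundary and changes at macroscopic distances.
\end{remark}

We turn to the KPZ region. For large $Y$ and $X/Y$ close to $1$, the function
$$H(r)=\frac{Yu}{u+r}-\frac{Xs}{s+r}+\frac r{w+r}$$
has a non-degenerate local maximum $r_*$ near $\sqrt{us}$. In this region we put $\fh=H(r_*)$ and $\sigma=(-r_*^2H''(r_*)/2)^{1/3}$.

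\begin{theorem}\label{T2}
There is $\epsilon>0$ such that, if $M\to\infty$ and $(X,Y)$ tends to a point of
$$\mathcal K=\{(X,Y):Y>1/\epsilon,\ |X/Y-1|<\epsilon\},$$
then for every $t\in\mathbb R$
$$\PP\Big(\frac{M\fh-h(x,y)}{\sigma M^{1/3}}\le t\Big)\to F_{\rm GUE}(t),$$
where $F_{\rm GUE}$ is the Tracy--Widom distribution \cite{TW}.
\end{theorem}

Both theorems hold for all $1<s<u<w$, for the same measure and on the same length scale. Together they prove the conjectured coexistence for one-point laws. We do not prove joint convergence to a Gaussian free field, and we do not expect the sets $\mathcal L$ and $\mathcal K$ to be maximal.

We now describe the main ideas. We first write $\E e^{\tau h}$ as a $y$-fold integral, whose integrand is a product of two determinants and a smooth pair interaction. Gaussian fields decouple the interaction, in the spirit of Korepin's dual fields \cite{K}, and leave an average of single determinants. The mechanism that then produces the dressed charge is the one found for the XXZ chain by Kitanine, Kozlowski, Maillet, Slavnov and Terras \cite{KKMST}, whose derivation assumes that certain series may be expanded term by term. The essential difficulty is to control the determinants for large fields, with exactly the right powers of $\log y$. We do this in Proposition \ref{large} by comparison with a Coulomb gas on a field-dependent curve. That gas is estimated through the Grunsky operator, a tool used for such gases by Johansson \cite{J}.

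For Theorem \ref{T2} we replace $\psi$ by a smaller function, whose averages can be computed with the Yang--Baxter equation and an identity of Borodin \cite{B}. The resulting minorant of $\PP$ has Tracy--Widom asymptotics, and therefore carries almost all of the mass.

\subsection{Outline}
Section \ref{S2} derives the exact formula. Section \ref{S3} proves Theorem \ref{T1} from two determinant estimates, which are established in Section \ref{S4}. Section \ref{S5} proves Theorem \ref{T2}.

\section{An exact formula for the height function}\label{S2}
In this section we work with $k$ rows whose parameters $u_i\in(s,w)$ are distinct. The density of $\PP$ is then $\psi\prod_if(w,u_i)^{-M}$, and $h=h(x,k)$. When $f$ or $\phi$ is applied to tuples we mean the product over all entries. We put $f^*(\bz)=\prod_{i\ne j}f(z_i,z_j)$ and $\mathsf V(\bz)=\prod_{i<j}(z_j-z_i)$, and $\Sym$ is the sum over permutations of the variables.

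\subsection{Symmetric rational functions}\label{S21}
In \cite{D} the boundary weight, divided by its value at $M=0$, is $\sum_\nu(-s)^{|\nu|-|\lambda|}\mathsf G^c_{\lambda/\nu}(v,\dots,v)$, where $\nu$ has distinct positive parts. Turn the $M$ rows defining $\mathsf G^c$ upside down, exchange empty and occupied horizontal edges, and multiply each vertex weight in columns $1,\dots,L$ by $\phi(w)$. The vertices without a turn get the weights $1,1,\phi(w),q\phi(w)$. The others come in pairs of weight $(1-\phi(w))(1-q\phi(w))$. So this ratio is the function \eqref{psi}.

For strictly decreasing $\lambda\in\mathbb Z^k$ let
$$\mathsf R_\lambda(\bu)=\Sym\prod_{i<j}f(u_i,u_j)\prod_i\phi(u_i)^{\lambda_i},\qquad \mathsf R^*_\lambda(\bz)=\Sym\prod_{i<j}f(z_j,z_i)\prod_i\phi(z_i)^{-\lambda_i}.$$
We use three known formulas. The first is the symmetrization formula of \cite{BP}, recalled in \cite[Section 2.1]{D}. For $\lambda_k\ge1$ it reads
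\begin{equation}\label{law}
\St_\bu(\lambda^k=\lambda)=\mathsf R_\lambda(\bu)\prod_i\frac{(1-q)s}{u_i-s}.
\end{equation}
Both sides are rational in $q$ and the ratios $u_i/s$, so $q$ and $s$ may be treated as independent here. If $\lambda'$ consists of the first $n$ parts of $\lambda$ and $\lambda''$ of the others, then the definition gives
\begin{equation}\label{split}
\mathsf R_\lambda(\bu)=\sum_{|I|=n}f(\bu_I,\bu_{I^c})\,\mathsf R_{\lambda'}(\bu_I)\,\mathsf R_{\lambda''}(\bu_{I^c}).
\end{equation}
The second formula is from \cite[Section 3]{DR}. For $\lambda_k\ge1$ and $s<R<w$,
\begin{equation}\label{intpsi}
\psi(\lambda)=\oint_{|z_i|=R}\prod_{i<j}\frac1{f(z_i,z_j)}\prod_i\frac{f(w,z_i)^M\phi(z_i)^{-\lambda_i}}{z_i-qs}\frac{dz_i}{2\pi\iota}.
\end{equation}
The third involves the Izergin determinant
$$\mathsf I(\bz|\bu)=\frac{\prod_{i,j}(z_i-qu_j)}{\prod_{i<j}(z_j-z_i)(u_i-u_j)}\det\Big[\frac1{(z_i-u_j)(z_i-qu_j)}\Big].$$
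If $|\phi(u_i)|<|\phi(z_j)|$ for all $i,j$, then
\begin{equation}\label{cauchy}
\sum_{\lambda_1>\dots>\lambda_k\ge1}\mathsf R_\lambda(\bu)\mathsf R^*_\lambda(\bz)=\mathsf I(\bz|\bu)\prod_i\frac{(u_i-s)(z_i-qs)}{(1-q)s}.
\end{equation}
This is \cite[Proposition 6]{CCP} with $x_i=q^{1/2}\phi(u_i)$, $y_i=q^{-1/2}/\phi(z_i)$ and $\tau=-q^{1/2}-q^{-1/2}$. Substituting $\lambda_i\to1-\lambda_{k+1-i}$ gives a companion identity. Under the opposite inequalities, the sum over $0\ge\lambda_1>\dots>\lambda_k$ equals the right side of \eqref{cauchy} with $\mathsf I(\bu|\bz)$ in place of $\mathsf I(\bz|\bu)$.

\subsection{The generating function}
Let $\gamma_+$ be a counterclockwise circle around $0$ with radius in $(\max u_i,w)$, and let $\gamma_-$ be a clockwise one with radius in $(s,\min u_i)$. Write $\mathbf 1_+$ for the indicator of $\gamma_+$, and put
$$\Phi(z)=f(w,z)^Mf(z,s)^x,\qquad a(z,z')=\begin{cases}z-qz',&z\in\gamma_+,\\ z'-qz,&z\in\gamma_-.\end{cases}$$

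\begin{proposition}\label{exact}
For $\tau\in\mathbb C$ we have
$$\E e^{\tau h}=\frac1{k!}\int_{(\gamma_+\sqcup\gamma_-)^k}W(\bz,\bu)\prod_ie^{\tau\mathbf 1_+(z_i)}\frac{\Phi(z_i)}{\Phi(u_i)}\frac{dz_i}{2\pi\iota},$$
where
$$W(\bz,\bu)=\frac{\mathsf V(\bz)}{\mathsf V(\bu)}\det\Big[\frac{(1-q)z_i}{(z_i-u_j)a(z_i,u_j)}\Big]\prod_{i,j}\frac{a(z_i,u_j)}{a(z_i,z_j)}.$$
\end{proposition}

\begin{proof}
Fix $n$ and write $\bz^+=(z_1,\dots,z_n)$, $\bz^-=(z_{n+1},\dots,z_k)$. Take $\gamma_+$ as the contour in \eqref{intpsi}, and shrink $z_k,\dots,z_{n+1}$ in this order to a small circle around $s$. We cross only poles $z_i=qz_j$ with $j>i$. In such a residue the pole of order $\lambda_j$ at $z_j=s$ is cancelled by the zero of order $\lambda_i-1$ at $z_i=qs$. The apparent poles at $z_j=z_l$ are cancelled by the zeros of $1/f$. So these residues integrate to zero.

The new integral vanishes when $\lambda_k\le0$. We may therefore sum over all integers $\lambda_1>\dots>\lambda_n>x\ge\lambda_{n+1}>\dots>\lambda_k$. We symmetrize in $\bz^+$ and in $\bz^-$, and use \eqref{law}, \eqref{split} and both forms of \eqref{cauchy}. This gives
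$$\PP(h=n)=\frac1{n!(k-n)!}\oint W_n(\bz,\bu)\prod_i\frac{\Phi(z_i)}{\Phi(u_i)}\frac{dz_i}{2\pi\iota},$$
$$W_n=\sum_{|I|=n}\frac{f(\bu_I,\bu_{I^c})\,\mathsf I(\bz^+|\bu_I)\,\mathsf I(\bu_{I^c}|\bz^-)}{f(\bz^+,\bz^-)f^*(\bz^+)f^*(\bz^-)}.$$
Against symmetric functions of $\bz^-$, the factor $1/f^*(\bz^-)$ may be replaced by a constant multiple of $\prod_{n<i<j}f(z_i,z_j)^{-1}$. The poles at $s$ and the zeros at $qs$ now all have order $x$. So the same argument lets us enlarge the small circle to $\gamma_-$, at the cost of a sign $(-1)^{k-n}$.

It remains to show that $W_n=(-1)^{k-n}W$. This is a form of a summation identity from \cite{BPRS}, and we include a proof. For $n=0$ it is the definition of $\mathsf I$. For $n\ge1$, multiply both sides by the denominator of $W_n$. They become rational functions of $z_1$ that vanish at infinity and have only simple poles, at the points $u_j$. Indeed, the other apparent poles of $W$ are $z_1=z_i$ for $i\le n$ and $z_1=qz_i$ for $i>n$, and there two rows of the determinant are proportional. At $z_1=u_1$ the residue of each of $W_n$ and $W$ is $\prod_{j>1}f(u_1,u_j)/f(u_1,z_j)$ times the same function without $z_1$ and $u_1$. Symmetry in $\bu$ and induction on $n$ finish the proof.
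\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}
In this section we turn Proposition \ref{exact} into a Gaussian average of determinants and evaluate that average. We let all $u_i\to u$ and set
$$k=y,\qquad \eta=\mathsf b^{-1}\sqrt{k/M},\qquad x=\mathsf aM+\xi\mathsf d\sqrt{kM},\qquad z=u+\eta p.$$
Functions of $z$ are also viewed as functions of $p$. In Sections \ref{S3} and \ref{S4}, $\eta$ is small, $k$ is large, and all constants depend only on $s,u,w,\xi_0$. It is important that they do not depend on $\eta$.

\subsection{The dressed potential}
Let $\mathcal A=\{ue^{t}:|\Re t|\le\delta_0,\ |\operatorname{Im}t|\le\pi\}$ be a slit annulus inside $s<|z|<w$, with $e^{\delta_0}\le q^{-1/4}$. We deform $\gamma_\pm$ to arcs in $\mathcal A$ that join the two points $ue^{\pm\iota\pi}$, with $\gamma_+$ passing to the right of $u$ and $\gamma_-$ to the left. For holomorphic functions on $\mathcal A$ we use the norms $\|\beta\|=\sup|\beta|$ and $\|\alpha\|_*=\sup|\alpha|/|p|$.

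The entries of the determinant in $W$ are $\frac1{z-u_j}-\frac q{z-qu_j}$ on $\gamma_+$ and $\frac1{z-u_j}+\frac1{u_j-qz}$ on $\gamma_-$. So the first two factors of $W$, times $\prod dz_i$, tend to
$$\det[p_i^{j-1}]\,\det[p_i^{-j}+\sr_j(p_i)]\prod dp_i.$$
Here $\sr_j$ agrees on $\gamma_\pm$ with a function $\sr^\pm_j$ that is holomorphic on $\mathcal A$, and $\|\sr_j^\pm\|\le(C\eta)^j$.

Put $e_l(z)=((z/u)^l-1)/l$ for $l\ne0$ and $e_0=\log(z/u)$, so that $\|e_l\|_*\le C\eta q^{-|l|/4}$. Let
$$\Theta(z,z')=\log\frac{(z-qu)(z'-qz)}{(z-qz')(u-qz)}=\sum_{l\in\mathbb Z}q^{|l|}(u/z)^le_l(z').$$
With $E_l=\sum_je_l(z_j)$, expanding logarithms shows that the last factor of $W$ is
\begin{equation}\label{inter}
\prod_j\Big(\frac{(1-q)u}{z_j-qu}\Big)^k\cdot\exp\Big(-\sum_{l\ge1}lq^lE_lE_{-l}+\sum_{i,j}\mathbf 1_+(z_i)\Theta(z_i,z_j)\Big).
\end{equation}
We collect the one-body terms in
$$S_0=\log p+\log\frac{(1-q)u}{z-qu}+\frac1k\log\frac{\Phi(z)}{\Phi(u)}.$$
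Given a point $\zeta$, we write $d(p)=\dist(p,\{\zeta,\bar\zeta\})$ and $\langle\beta,\alpha\rangle=\frac1{2\pi\iota}\int_{\bar\zeta}^\zeta\beta\,d\alpha$, where the path passes to the right of $p=0$.

\begin{lemma}\label{dress}
There is a function $S$ with $\|S-S_0\|_*\le C\eta$, real for $p>0$, that has a simple critical point $\zeta=e^{\iota\arccos(\xi/2)}+O(\eta)$ and satisfies
\begin{equation}\label{fix}
S(z)=S_0(z)+\langle\Theta(\cdot,z),S\rangle.
\end{equation}
It has the following properties.
\begin{enumerate}
\item The component $\Omega$ of $\{\Re S<\Re S(\zeta)\}$ that contains $0$ lies in $|p|<2$, and $e^S$ maps it conformally onto a disc. Its boundary consists of a right arc $\Gamma_+$ and a left arc $\Gamma_-$, which meet at right angles at $\zeta$ and $\bar\zeta$.
\item There are paths from $\zeta,\bar\zeta$ to $z=ue^{\pm\iota\pi}$, called the tails, on which $\Re(S-S(\zeta))\le-cd^2$ and $\dist(p,\Omega)\ge cd$.
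\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of $\mathsf a,\mathsf b,\mathsf d$, we have $S_0=\log p+p^2/2-\xi p+O(\eta)$ on each fixed disc. Consider a small ball $\|S-S_0\|_*\le c$ of functions that are real for $p>0$. On it the critical point $\zeta$ is a Lipschitz function of $S$. Since $\|\Theta(z',\cdot)\|_*\le C\eta$, the last term of \eqref{fix} has norm and Lipschitz constant $O(\eta)$. So there is a unique fixed point in the ball.

The function $\Re(\log p+p^2/2-\xi p)$ attains its minimum over the unit circle at its two critical points, and its maximum over the vertical line through them at the same points. These extrema are non-degenerate, so the same holds for $\Re S$ on slightly displaced curves. Rouch\'e's theorem inside the displaced circle gives (1). The Laurent coefficients of $\log f(w,z)$ and $\log f(z,s)$ are non-negative, which gives $\Re S\le C-c|p|^2$ on $|z|=u$. For (2) we follow the displaced vertical line to a large fixed height, cross to the circle $|z|=u$, and continue along it.
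\end{proof}

Differentiating \eqref{fix} shows that $\rho=Yz\,dS/dz$ and $z_*=u+\eta\zeta$ solve \eqref{bethe}. Moreover, $M\fh=k\langle1,S\rangle$ and $(\mathsf Kg)(z)=\langle g,\Theta(z,\cdot)\rangle$.

\subsection{Reduction to determinants}
For $\alpha,\beta$ holomorphic on $\mathcal A$ define
\begin{equation}\label{defD}
\D(\alpha,\beta)=e^{-k\langle\beta,S\rangle}\det\Big[\int_{\gamma_+\sqcup\gamma_-}p^{i-1-k}(p^{-j}+\sr_j)\,e^{kS+\alpha+\beta\mathbf 1_+}\frac{dp}{2\pi\iota}\Big]_{i,j=1}^k.
\end{equation}
Let $g_l,g_l'$ be independent standard complex Gaussians, with expectation $\mathbf E$. Put
$$\boldsymbol\alpha=\eta^{-1/2}\sum_{l\in\mathbb Z}q^{|l|/2}g_le_l,\qquad \boldsymbol\beta=\eta^{1/2}\sum_{l\in\mathbb Z}q^{|l|/2}\bar g_l(u/z)^l,$$
$$\boldsymbol\alpha_0=\iota\sum_{l\ge1}\sqrt{lq^l}\,(g'_le_l+\bar g_l'e_{-l}).$$
The norms $\|\boldsymbol\alpha\|_*$, $\|\boldsymbol\alpha_0\|_*$ and $\|\boldsymbol\beta\|$ are at most
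$$\mathfrak n=C\sqrt\eta\sum_lq^{|l|/4}\big(|g_l|+|l|^{1/2}|g_l'|\big),\qquad\text{and}\qquad \mathbf Ee^{c\mathfrak n^2/\eta}\le C.$$
We apply $\mathbf Ee^{gA+\bar gB}=e^{AB}$ to \eqref{inter}, and use \eqref{fix} and Andr\'eief's identity. Proposition \ref{exact} becomes
\begin{equation}\label{HS}
\E e^{\tau(h-M\fh)}=\mathbf E\,\D(A\boldsymbol\alpha+\boldsymbol\alpha_0,\ \tau+\boldsymbol\beta/A)
\end{equation}
with $A=1$. In fact $A$ may be any positive function of $\mathfrak n$ that is bounded above and below. Indeed, the rotation $(g_l)\mapsto(e^{\iota\theta}g_l)$ preserves $\mathbf E$ and $\mathfrak n$. Averaging over $\theta$ extracts the constant term of a Laurent series in $A$, and that term does not depend on $A$.

We need two estimates, whose proofs are postponed to Section \ref{S4}. Put
$$L(m)=\log(e+k/m),\qquad Q(\beta)=\frac{\beta(\zeta)^2+\beta(\bar\zeta)^2}{8\pi^2}.$$

\begin{proposition}\label{large}
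If $m\ge1$, $\|\alpha\|_*\le mL(m)$ and $\|\beta\|\le m$, then $|\D(\alpha,\beta)|\le e^{Cm^2L(m)}$.
\end{proposition}

\begin{proposition}\label{small}
There are a constant $\epsilon_0>0$ and a number $\mathsf A=1+O(\eta)$, independent of $\alpha$ and $\beta$, such that for $\|\alpha\|_*\le\epsilon_0\log k$ and $\|\beta\|\le\epsilon_0$
$$\D(\alpha,\beta)=e^{\langle\beta,\alpha\rangle+Q(\beta)\log k}\big(\mathsf A+O(\|\beta\|+k^{-1/4})\big).$$
\end{proposition}

\subsection{Asymptotic analysis}
We now prove Theorem \ref{T1} by taking $\tau=t/\sqrt{\log k}$ in \eqref{HS}.

\smallskip\noindent{\bf Step 1.} On the event $\mathfrak n>\frac12\epsilon_0\sqrt{\log k}$, define $m\ge2$ by $m^2L(m)=4\mathfrak n^2+4L(1)$ and choose $A=\sqrt{L(m)}$. Proposition \ref{large} gives $|\D|\le k^Ce^{C\mathfrak n^2}$. So this event contributes at most $Ck^{C-c\epsilon_0^2/\eta}$, which tends to zero once $\eta$ is below a fixed constant.

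\smallskip\noindent{\bf Step 2.} On the complementary event choose $A=\sqrt{\log k}$. Proposition \ref{small} applies, and its exponential factor is at most $C_te^{C\mathfrak n^2}$, which is square integrable for small $\eta$. Hence
$$\E e^{\tau(h-M\fh)}=\mathsf A\,\mathbf E\exp\big(\langle t+\boldsymbol\beta,\boldsymbol\alpha\rangle+Q(t+\boldsymbol\beta)\big)+o(1).$$

\smallskip\noindent{\bf Step 3.} We use the shift rule $\mathbf E[e^{cg}F(g,\bar g)]=\mathbf EF(g,\bar g+c)$. Since $\mathbf E[\boldsymbol\beta(z)\boldsymbol\alpha(z')]=\Theta(z,z')$, removing the factor $e^{t\langle Z,\boldsymbol\alpha\rangle}$ shifts $\boldsymbol\beta$ by $t\mathsf KZ=tZ-t$. The last expectation therefore equals
$$\mathbf E\exp\big(\langle\boldsymbol\beta,\boldsymbol\alpha\rangle+Q(tZ+\boldsymbol\beta)\big)=e^{Q(tZ)}\,\mathbf Ee^{\langle\boldsymbol\beta,\boldsymbol\alpha\rangle},$$
where we averaged again over the rotation, which fixes $\langle\boldsymbol\beta,\boldsymbol\alpha\rangle$. The case $t=0$ shows that $\mathsf A\,\mathbf Ee^{\langle\boldsymbol\beta,\boldsymbol\alpha\rangle}=1+o(1)$. As $Q(tZ)=\mathcal Z^2t^2/4\pi^2$, the theorem follows. \qed

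\section{Proof of Propositions \ref{large} and \ref{small}}\label{S4}
In this section we estimate the determinant \eqref{defD}, first for arbitrary fields and then, more precisely, for small ones.

\subsection{Proof of Proposition \ref{large}}
Write $L=L(m)$. We fix a large constant $C_0$ and then a small constant $\delta$. Suppose first that $m\ge\delta k$, and let $\gamma_\pm$ consist of $\Gamma_\pm$ and the tails. By Lemma \ref{dress} each entry in \eqref{defD} is at most $e^{Cm^2/k}$, and the claim follows. From now on $m<\delta k$, and we put $r=\sqrt{C_0m/k}$. Then $L/4\le\log(1/r)\le L$.

\smallskip\noindent{\bf Step 1.} In this step we adapt the contour to $\alpha$. Let
$$\varrho=\frac{p-\zeta}{p-\bar\zeta},\qquad \mu=\frac{\alpha(\zeta)-\alpha(\bar\zeta)}{4\log r},\qquad \tilde\alpha=\alpha-\frac{\alpha(\zeta)+\alpha(\bar\zeta)}2-2\mu\log\varrho,$$
with the logarithm cut along the tails. Then $|\mu|\le Cm$. By the choice of $\mu$, for $d\ge cr$ we have
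\begin{equation}\label{tal}
|\tilde\alpha|\le Cm\big(1+|\log(d/r)|+Ld\big)\le Ckd^2/C_0,
\end{equation}
where $C$ does not depend on $C_0$.

The domains $\Omega_r=\{p\in\Omega:\Re S<\Re S(\zeta)-r^2\}$ are uniformly Lipschitz. On the set $\{\dist(p,\Omega_r)<cd\}$ we have $d\ge cr$ and $|(e^S)'|\asymp d$. By \eqref{tal} and Rouch\'e's theorem, the equation $e^{S(T)+\tilde\alpha(T)/k}=e^{S(p)}$ defines there a holomorphic map $T(p)$, with $|T-p|\le Cd/C_0$ and $|T'-1|\le C/C_0$.

For large $C_0$ it follows that $\tilde\Omega=T(\Omega_r)$ is bounded by a curve $\tilde\Gamma$ with bounded chord-arc constant, at distance $\asymp r$ from $\zeta$ and $\bar\zeta$. A constant multiple $\sy$ of $e^{S+\tilde\alpha/k}$ maps $\tilde\Omega$ conformally onto the unit disc, and $\sy(0)=0$. Comparing leading terms at $p=0$ gives
\begin{equation}\label{wt}
e^{kS+\alpha}=\Big(\frac{\sy}{\sy'(0)}\Big)^k\Big(\frac\varrho{\varrho(0)}\Big)^{2\mu}.
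\end{equation}

We cut $\tilde\Gamma$ into a right arc $\tilde\Gamma_+$ and a left arc $\tilde\Gamma_-$ at two points with $d\asymp r$. We join these points to the tails by paths of length $O(r)$ on which $d\asymp r$. We take $\gamma_\pm$ to be $\tilde\Gamma_\pm$ together with the modified tails. On the latter, \eqref{tal} gives $|\sy|^k\le e^{Cm-ckd^2}$.

Let $\mathcal H=L^2(\gamma_+\sqcup\gamma_-,|e^{kS+\alpha+\beta\mathbf 1_+}|\,|dp|/2\pi)$. By Andr\'eief's identity and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|e^{k\langle\beta,S\rangle}\D(\alpha,\beta)|^2\le\operatorname{Gram}_{\mathcal H}(p^{-j})_{j\le k}\cdot\operatorname{Gram}_{\mathcal H}(p^{-j}+\sr_j)_{j\le k},
\end{equation}
where $\operatorname{Gram}$ denotes the Gram determinant. Let $G_0$ be the Gram determinant of the restrictions of $p^{-1},\dots,p^{-k}$ to $\tilde\Gamma$.

\smallskip\noindent{\bf Step 2.} We show that $G_0\le\exp(k\Re\langle\beta,S\rangle+Cm^2L)$. Let $\mathsf p$ be the inverse of $\sy$, and put $\Lambda(t)=\log\frac{\mathsf p(t)}{t\mathsf p'(0)}$. The Grunsky matrix $B=(b_{ll'})$ is defined by
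$$\log\frac{\mathsf p(t)-\mathsf p(t')}{\mathsf p'(0)(t-t')}=\Lambda(t)+\Lambda(t')+\sum_{l,l'\ge1}\frac{b_{ll'}}{\sqrt{ll'}}t^lt'^{l'}.$$
We write $G_0$ as a $k$-fold integral, substitute $p_i=\mathsf p(t_i)$, and use \eqref{wt}. This gives
$$G_0=\E_{\rm CUE}\exp\Big(\Re\sum_{l,l'}\frac{b_{ll'}}{\sqrt{ll'}}P_lP_{l'}+\sum_iF(t_i)\Big),\qquad F=\Re\Big(2\mu\log\frac\varrho{\varrho(0)}+\beta\mathbf 1_+\Big),$$
where the $t_i$ are the eigenvalues of a Haar unitary $k\times k$ matrix and $P_l=\sum_it_i^l$.

The curves $\tilde\Gamma$ are uniform quasicircles, so $\|B\|\le1-c$ by \cite[Section 9.4]{P}. By Parseval's identity,
$$\|B\|_{\rm HS}^2=\frac1{\pi^2}\iint_{\tilde\Omega\times\tilde\Omega}\Big|\frac{\sy'(p)\sy'(p')}{(\sy(p)-\sy(p'))^2}-\frac1{(p-p')^2}\Big|^2$$
with respect to area. Near a corner of $\Omega$, the function $e^S$ is a constant plus the square of a local coordinate that ranges in a quadrant. Hence $|\sy(p)-\sy(p')|\ge c|p-p'|(d(p)+d(p'))$ on $\tilde\Omega$. Using this, and Cauchy's estimates when $|p-p'|\le cd(p)$, we bound the integrand by $C(|p-p'|+d(p))^{-4}$. Thus $\|B\|^2_{\rm HS}\le C\int_{\tilde\Omega}d^{-2}\le CL$.

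The first term of $F$ is harmonic in $\tilde\Omega$ and has mean zero on the circle. So $k$ times the mean of $F$ is
$$\Re\frac1{2\pi\iota}\int_{\tilde\Gamma_+}\beta\,(k\,dS+d\tilde\alpha)=k\Re\langle\beta,S\rangle+O(mkr^2+m^2L).$$
Let $\theta(t)$ be the distance from $t$ to the nearer jump of $F$. Then $d(\mathsf p(t))^2\asymp r^2+\theta$. By changing $F$ on two arcs of length $r^2$ we obtain a continuous $\tilde F\ge F$ with $|\tilde F'|\le Cm/(r^2+\theta)$, whose mean is larger by $O(mr^2)$. The derivative bound implies that the Fourier coefficients of $\tilde F$ satisfy $\sum_{l\ge1}l|\tilde F_l|^2\le Cm^2L$.

For a power series $J$ in $P_1,P_2,\dots$, the quantity $\E_{\rm CUE}|J|^2$ can only increase when each $P_l$ is replaced by $\sqrt l\,g_l$. Indeed, all Schur functions are orthonormal in the Gaussian space, while under the CUE those with at most $k$ rows are orthonormal and the others vanish. We apply this to
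$$J=\exp\Big(\frac12\sum_{l,l'}\frac{b_{ll'}}{\sqrt{ll'}}P_lP_{l'}+\sum_{l\ge1}\tilde F_lP_l\Big)$$
and compute the Gaussian integral. The result is
$$G_0\le e^{k\tilde F_0}\det(1-BB^*)^{-1/2}\exp\Big(\frac{\sum_{l\ge1}l|\tilde F_l|^2}{1-\|B\|}\Big),$$
which gives the claimed bound.

\smallskip\noindent{\bf Step 3.} It remains to show that both factors in \eqref{CS} are at most $G_0e^{Cm^2L}$. Let $V$ be the space of functions $\pi=\sum_{j=1}^k\pi_jp^{-j}$, normed by the $\mathcal H$-norm of their restriction to $\tilde\Gamma$. Let $\mathcal E:V\to\mathcal H$ be the restriction to the tails. For the second factor we add $\sr\pi=\sum_j\pi_j\sr_j$ to $\mathcal E\pi$. Each factor is then at most $G_0\prod_j(1+s_j)^2$, where $s_j$ are the singular values of $\mathcal E$. So it suffices to prove
\begin{equation}\label{sv}
s_1\le e^{CmL},\qquad s_j\le e^{-cj}\quad\text{for }j\ge Cm.
\end{equation}

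Let $i\ge m$ be an integer and $C_1$ a large constant. Consider those $\pi\in V$ for which
\begin{itemize}
\item $\pi$ vanishes to order $C_1i$ at $\zeta$ and $\bar\zeta$;
\item $\pi_1=\dots=\pi_i=0$;
\item $\sr^+\pi$ and $\sr^-\pi$ vanish to order $\lceil|\mu|\rceil$ at $\zeta$ and $\bar\zeta$.
\end{itemize}
They form a subspace of codimension at most $Ci$. It is trivial when $2C_1i\ge k$, so we may assume that $R=\sqrt{i/k}$ is small. Put $U=|\varrho|^{2\Re\mu}|\pi|^2$, normalized by $\int_{\tilde\Gamma}U|dp|=1$. By the first condition, $\log U$ is subharmonic away from $0$.

Inside $\tilde\Gamma$ we apply Cauchy's formula to $\sy^k\varrho^\mu\pi$. Outside we apply it to the outer function with boundary modulus $U^{1/2}$, which dominates $U^{1/2}$. This gives
$$U\le e^{Cm}\big(1+\dist(p,\tilde\Gamma)^{-1}\big)\times\begin{cases}|\sy|^{-2k}&\text{inside},\\1&\text{outside}.\end{cases}$$
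Where $d\le3R$ we have $|\sy|^{-2k}\le e^{Ci}$ in $\tilde\Omega$. The sub-mean inequality for $\log U$ therefore gives $U\le e^{Ci}/R$ on the circles $d=2R$, with $C$ independent of $C_1$. For large $C_1$, Schwarz's lemma yields $U\le e^{-i}/R$ for $d\le R$. On the part of the tails with $d\ge R$ we use $|\sy|^k\le e^{Cm-ckd^2}$. Together these bounds give $\int_{\rm tails}U|\sy|^k|dp|\le e^{Cm-ci}$.

Next, the bound on $|p|=3$ gives $|\pi_j|\le3^je^{Cm}$. By the second condition $\|\sr^\pm\pi\|\le e^{Cm-i}$. By the third condition and the maximum principle, also $|\varrho^\mu\sr^\pm\pi|\le e^{Cm-i}$. In view of \eqref{wt}, $\mathcal E$ has norm at most $e^{Cm-ci}$ on our subspace. This proves the second part of \eqref{sv}.

For arbitrary $\pi\in V$, the same Cauchy and sub-mean estimates hold with $\mu=0$ and $i=\lceil m\rceil$. Since $|\varrho^\mu|^{\pm1}\le e^{CmL}$ on $\gamma_\pm$, they give $s_1\le e^{CmL}$. \qed

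\subsection{Proof of Proposition \ref{small}}
We let $\gamma_\pm$ consist of $\Gamma_\pm$ and the tails. For $t\in[0,1]$ let $\mathsf M_t$ be the matrix in \eqref{defD}, with $t\beta$ in place of $\beta$ and without the terms $\sr_j$. The matrix $\mathsf M_0$ is unitriangular. Up to the order of its columns, $\mathsf M_t$ is the moment matrix of the weight $p^{-2k}\sw\,dp/2\pi\iota$, where
$$\sw=\sw_0e^{t\beta\mathbf 1_+},\qquad \sw_0=e^{kS+\alpha}.$$
Below we only use the product of this weight with its reproducing kernel. We may therefore multiply the weight by a constant and assume that $\Re S=0$ on $\partial\Omega$.

\smallskip\noindent{\bf Step 1.} We apply the steepest descent method of \cite{DZ} to the Riemann--Hilbert problem of \cite{FIK}. That problem asks for a $2\times2$ matrix $\mathbf F$ with jump $\left(\begin{smallmatrix}1&p^{-2k}\sw\\0&1\end{smallmatrix}\right)$ on $\gamma_\pm$ and with $\mathbf F=(I+O(1/p))p^{k\sigma_3}$ at infinity, where $\sigma_3=\operatorname{diag}(1,-1)$. If it is solvable, then $\mathsf M_t$ is invertible and the reproducing kernel is $\det(\mathbf F_1(p'),\mathbf F_1(p))/(p-p')$. Here a subscript denotes a column.

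Put $\mathbf T=\mathbf Fp^{-k\sigma_3}$ outside $\Omega$, and $\mathbf T=\mathbf F\left(\begin{smallmatrix}0&-p^{-k}\sw_0\\p^k/\sw_0&0\end{smallmatrix}\right)$ inside. The jump of $\mathbf T$ on $\partial\Omega$ is
$$\begin{pmatrix}1&0\\\sw^{-1}&1\end{pmatrix}e^{t\beta\mathbf 1_+\sigma_3}\begin{pmatrix}1&-\sw_0e^{-t\beta\mathbf 1_+}\\0&1\end{pmatrix}.$$
We move the lower triangular factors to arcs outside $\Omega$ and the upper triangular ones to an arc inside, all joining $\bar\zeta$ to $\zeta$. Call the new matrix $\tilde{\mathbf T}$. Away from $\zeta$ and $\bar\zeta$ its jumps are exponentially close to $I$, except for the diagonal jump on $\Gamma_+$. The latter is the jump of $\mathsf g^{\sigma_3}$, where
$$\mathsf g(p)=\exp\Big(\frac t{2\pi\iota}\int_{\Gamma_+}\frac{\beta(p')\,dp'}{p'-p}\Big).$$

In a fixed small disc around $\zeta$ put $\ell^2/2=k(S-S(\zeta))$, $\nu=t\beta(p)/2\pi\iota$ and $\mathsf t^2=e^{kS(\zeta)+\alpha}$. Replacing $\sw_0$ by $e^{\ell^2/2}$ and $t\beta$ by $2\pi\iota\nu$ in the jumps gives the parabolic cylinder problem \cite[Chapter 9]{FIKN}. Its solution $\mathbf P(\ell,\nu)$ is holomorphic in $\nu$ near $0$ and locally bounded in $\ell$. At infinity it has a differentiable expansion $(I+O(1/\ell))\ell^{\nu\sigma_3}$. We use the local parametrix
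$$\mathsf e^{\sigma_3}\,\mathbf P(\ell,\nu)\,\mathsf t^{-\sigma_3},\qquad \mathsf e=\mathsf t\,\mathsf g\,\ell^{-\nu}.$$
The function $\mathsf e$ is holomorphic in the disc, with $\mathsf e^{\pm1}=O(k^{C\epsilon_0})$ and $\mathsf e'/\mathsf e=O(\log k)$. The construction at $\bar\zeta$ is the same, with exponent $-\nu$.

On the boundaries of the discs the parametrices match $\mathsf g^{\sigma_3}$ up to $I+O(k^{-1/2+C\epsilon_0})$. For small $\epsilon_0$ the small-norm theorem shows that the problem is solvable. It also shows that $\tilde{\mathbf T}$ equals the parametrix times a left factor $I+O(k^{-2/5})$, whose derivative is $O(k^{-2/5})$.

Put $\mathbf N=\tilde{\mathbf T}^{-1}\tilde{\mathbf T}'$, and extend $\mathsf t$ outside the discs by $e^{\alpha/2}$. Differentiating the parametrix gives, on bounded parts of $\gamma_\pm$,
\begin{equation}\label{N}
\mathsf t^{-\sigma_3}\mathbf N\,\mathsf t^{\sigma_3}=\mathbf 1_{\{d\ge k^{-1/2}\}}\frac{\mathsf g'}{\mathsf g}\sigma_3+O\Big(\frac{\sqrt k}{(1+\sqrt k\,d)^{3/2}}\Big).
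\end{equation}
Indeed, for $|\ell|\ge1$ the local parametrix contributes an error $O\big((\sqrt k|\ell|^{-2}+|\ell|^{-1}\log k)|\ell|^{2|\nu|}\big)$. The error in \eqref{N} has bounded integral along $\gamma_\pm$.

\smallskip\noindent{\bf Step 2.} We compute $\det\mathsf M_1$. With boundary values taken from outside $\Omega$,
$$\partial_t\log\det\mathsf M_t=\frac1{2\pi\iota}\int_{\gamma_+}\beta\,\sw\det(\mathbf T_1,\mathbf T_1')\,dp.$$
On the tails $\sw\det(\mathbf T_1,\mathbf T_1')=\sw\mathbf N_{21}$. On $\Gamma_\pm$ we have $\mathbf T_1=\tilde{\mathbf T}_1-\sw^{-1}\tilde{\mathbf T}_2$, and so
$$\sw\det(\mathbf T_1,\mathbf T_1')=\sw'/\sw+\mathbf N_{11}-\mathbf N_{22}+\sw\mathbf N_{21}-\sw^{-1}\mathbf N_{12}.$$
Here $|\sw\mathsf t^{-2}|\asymp1$ on $\Gamma_+$, while $|\sw\mathsf t^{-2}|\le Ce^{-ckd^2}$ on the tails. Also
$$\frac{\mathsf g'}{\mathsf g}=\frac t{2\pi\iota}\Big(\frac{\beta(\zeta)}{p-\zeta}-\frac{\beta(\bar\zeta)}{p-\bar\zeta}\Big)+O(1+|\log d|).$$
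Thus \eqref{N} gives $\partial_t\log\det\mathsf M_t=\langle\beta,kS+\alpha\rangle+2tQ(\beta)\log k+O(\|\beta\|)$. Integrating in $t$,
$$\log\det\mathsf M_1=k\langle\beta,S\rangle+\langle\beta,\alpha\rangle+Q(\beta)\log k+O(\|\beta\|).$$

\smallskip\noindent{\bf Step 3.} Restoring the terms $\sr_j$ multiplies $\det\mathsf M_1$ by $\det(I+\mathsf G)$, where
$$\sum_{i=1}^k\mathsf G_{ij}\,p'^{-i}=\int_{\gamma_+\sqcup\gamma_-}\sr_j(p)\,\sw(p)\frac{\det(\mathbf T_1(p'),\mathbf T_1(p))}{p-p'}\frac{dp}{2\pi\iota}.$$
Take $|p'|=3$ and insert $\sw\mathbf T_1=\sw\tilde{\mathbf T}_1-\tilde{\mathbf T}_2$ on $\partial\Omega$. By Step 1, the kernel that multiplies $\sr_j$ equals $\frac{\mathsf g(p')/\mathsf g(p)}{p'-p}$ on $\partial\Omega$ and zero on the tails, up to an error $O(k^{-1/4})$ in $L^1(|dp|)$. The ratio $\mathsf g(p')/\mathsf g(p)$ is $1+O(\|\beta\|)$ in the same norm. Hence
$$\mathsf G_{ij}=\mathsf G^0_{ij}+O\big(3^i(C\eta)^j(\|\beta\|+k^{-1/4})\big),\qquad \mathsf G^0_{ij}=\int_{\partial\Omega}p^{i-1}\sr_j\frac{dp}{2\pi\iota}.$$
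After conjugation by $\operatorname{diag}(6^{-i})$, the matrix $\mathsf G^0$ has trace norm $O(\eta)$, and the error has trace norm $O(\|\beta\|+k^{-1/4})$. The proposition follows with $\mathsf A=\det(I+\mathsf G^0)$. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}
In this section $N=y$ and $h=h(x,N)$. We construct a measure $\mathbb Q\le\PP$, find a formula for it, and compute the limit of that formula.

\subsection{A solvable minorant}
Define $\Psi(\lambda)$ as in \eqref{psi}, but with no paths entering the $M$ rows from the left. Let $\lambda^+$ consist of the numbers $\lambda_i-x$ for which $\lambda_i>x$. The stochastic six-vertex model is attractive \cite[Section 2]{A1}: if some entering paths are removed, there is a coupling in which the set of occupied edges decreases. Emptying the $M$ rows after column $x$ therefore shows that $\psi(\lambda)\ge\phi(w)^{-Mx}\Psi(\lambda^+)$. With $\Xi(z)=f(z,u)^N\phi(z)^x$, this means that
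\begin{equation}\label{minor}
d\mathbb Q:=\Xi(w)^{-M}\,\Psi(\lambda^+)\,d\St_{(u,\dots,u)}\le d\PP.
\end{equation}

\begin{lemma}\label{YB}
For distinct $u_1,\dots,u_n\in(s,w)$ we have
$$\int\Psi\,d\St_\bu=\sum_{|K|=M}f(\bu_K,\bu_{K^c})\,\mathsf W(\bu_K),$$
where
$$\mathsf W(\bz)=\Sym\prod_{a<b}f(z_b,z_a)\prod_{a=1}^M\frac{(1-q)w\,f(w,z_a)^{a-1}}{w-z_a}.$$
\end{lemma}

\begin{proof}
Place the $M$ empty $w$-rows above the $n$ occupied $u$-rows. Call a state of the rows {\em good} if exactly the $w$-rows are occupied. The integral is the limit, as $L\to\infty$, of $\phi(w)^{-ML}$ times the probability that the state after column $L$ is good.

The states form a Markov chain with a triangular transition matrix. Its diagonal entries are the products of $\phi$ over the occupied rows. Every other state with at least $M$ paths has diagonal entry less than $\phi(w)^M$ and cannot be reached from the good state. So such states have probability $o(\phi(w)^{ML})$.

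Now let the $u$-lines cross the $w$-lines after column $L$, in stochastic vertices where the $u$-lines are vertical. The good state stays good with probability $f(w,\bu)^{-M}$. By the Yang--Baxter equation the crossing can be moved to the left of column $1$, so that the $w$-rows lie at the bottom. For a good outcome they must then all be filled in the crossing and keep their paths for $L$ columns, while the $u$-rows empty with probability tending to one. Therefore
$$\int\Psi\,d\St_\bu=f(w,\bu)^M\cdot\mathrm{Prob}(\text{the crossing fills all $w$-lines}).$$
Reflected in the diagonal, the crossing is the stochastic model with $(q,s)$ replaced by $(1/q,w)$. The event is that its $M$ smallest parts are $M,\dots,1$. Under this replacement $f(a,b)$ becomes $f(b,a)/q$ and $\phi(z)$ becomes $q/f(w,z)$. Formulas \eqref{law} and \eqref{split} now give the claim.
\end{proof}

\subsection{Pre-limit formula}
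Put $m=\lfloor M\fh-t\sigma M^{1/3}\rfloor$ and $g(h)=\prod_{i\ge0}(1+q^{h-m+i})^{-1}$. For distinct $u_1,\dots,u_N$ near $u$, we split $\lambda$ at $x$ by \eqref{split}, apply Lemma \ref{YB} to $\lambda^+$, and recombine the remaining variables by \eqref{split}. This gives
\begin{equation}\label{mix}
\int\Psi(\lambda^+)g(h)\,d\St_\bu=\sum_{|K|=M}f(\bu_K,\bu_{K^c})\,\phi(\bu_K)^x\,\mathsf W(\bu_K)\int g(h+M)\,d\St_{\bu_{K^c}}.
\end{equation}

By \cite[Corollary 4.4]{B}, in the stochastic model with $n$ rows the average of $\prod_{i\ge0}(1+\kappa q^{h+i})^{-1}$ equals the average of $\prod_j(1+\kappa q^j)^{-1}$. The latter product runs over the integers outside $\{\nu_i+n-i:i\ge1\}$, where $\nu$ follows the Schur measure with the variables $1/u_i$ on one side and $x$ copies of $s$ on the other. These integers form a determinantal process \cite{O}. Consequently the last integral in \eqref{mix} is $\mathcal F(\bu_K)$, where
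$$\mathcal F(\bz)=\det\Big[\delta_{ij}-\frac1{1+q^{-i}}\oint_{\mathcal C_-}\frac{dz}{2\pi\iota}\oint_{\mathcal C_+}\frac{dz'}{2\pi\iota}\frac{\mathcal G(z)}{\mathcal G(z')}\frac{z^{-i-1}z'^j}{z'-z}\Big]_{\ell^2(\mathbb Z)},$$
$$\mathcal G(z)=z^{N-m}(1-s/z)^x\,\frac{\prod_{a=1}^M(1-z/z_a)}{\prod_{i=1}^N(1-z/u_i)}.$$
The contours $\mathcal C_\pm$ are close to the circle $|z|=\sqrt{us}$, with $\mathcal C_-$ inside $\mathcal C_+$. The function $\mathcal F$ is symmetric, and it is holomorphic when all $z_a$ lie outside $\mathcal C_+$, including at infinity.

We write \eqref{mix} as a sum of residues and let $u_i\to u$. The result is $\int g(h)\,d\mathbb Q=\mathcal J(w,\dots,w)$, where
\begin{equation}\label{J}
\mathcal J(w_1,\dots,w_M)=\oint\mathcal F(\bz)\prod_{a<b}\frac{f(w_a,z_b)}{f(z_a,z_b)}\prod_{a=1}^M\frac{\Xi(z_a)}{\Xi(w_a)}\frac{w_a}{w_a-z_a}\frac{dz_a}{2\pi\iota z_a}
\end{equation}
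and all $z_a$ run over a small circle around $u$.

\subsection{Asymptotic analysis}
We fix a small $\delta>0$, and take $\epsilon$ small in terms of $\delta$ and of the constants chosen in Step 2.

\smallskip\noindent{\bf Step 1.} We show that $\mathcal F(w,\dots,w)\to F_{\rm GUE}(t)$. When all $z_a=w$ we have $z\mathcal G'/\mathcal G=MH(-z)-m$. Write $z=-r_*e^\tau$, and let $\Sigma(\tau)$ be the primitive of $H(r_*e^\tau)-\fh$ that vanishes at $0$. Then $\Sigma=-\sigma^3\tau^3/3+O(\tau^4)$, and $\mathcal G$ is proportional to $e^{M\Sigma+(M\fh-m)\tau}$.

As $\epsilon\to0$, the function $H(-z)/Y$ tends to $\frac u{u-z}+\frac s{z-s}$. On $|z|=\sqrt{us}$ this is a Poisson kernel, so it is real and has a unique, non-degenerate minimum on the negative axis. Hence for small $\delta$, and then small $\epsilon$,
$$\pm\Re\Sigma(\iota\theta\pm\delta|\theta|)\ge c|\theta|^3\qquad\text{for }|\theta|\le\pi.$$
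We take $\mathcal C_\pm=\{\tau=\iota\theta\pm(\delta|\theta|+M^{-1/3})\}$.

After a diagonal conjugation, the operator in $\mathcal F$ is an integral of rank one operators built from the vectors $(1+q^{-i})^{-1/2}e^{-i\tau}$ and $(1+q^{-j})^{-1/2}e^{j\tau'}$. These vectors have squared norm $O(M^{1/3})$. By the cubic decay, the trace norm of the operator is bounded. Now rescale $\tau,\tau'$ by $\sigma^{-1}M^{-1/3}$ and $i,j$ by $-\sigma M^{1/3}$. By dominated convergence, the trace of each power of the operator tends to that of the Airy operator on $L^2(t,\infty)$. As the trace norms are bounded, the determinants converge.

\smallskip\noindent{\bf Step 2.} In this step we expand \eqref{J} into residues. Choose $r_1\in\sqrt{us}\cdot(e^{5\delta},e^{6\delta})$ with $u,w\notin r_1q^{\mathbb Z}$, and then a sufficiently small $\delta'>0$. Let $\mathcal C_a$ be the circle $|z|=r_1(1+\delta'a/M)$. We separate the poles at $w$ by setting
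$$w_a=w+\delta'\vartheta\omega^a,\qquad \omega=e^{2\pi\iota\sqrt2},\qquad |\vartheta|\le1.$$
The difference $\mathcal J(w_1,\dots,w_M)-\mathcal F(w_1,\dots,w_M)$ is holomorphic in $\vartheta$. To bound it at $\vartheta=0$ we may therefore assume that $|\vartheta|=1$. Since $|1-\omega^l|\ge c/l$, the points $1,\omega,\dots,\omega^T$ are $c/T$-separated. Thus
\begin{equation}\label{dioph}
\Big|\sum_{a=1}^M\omega^{al}\Big|\le Cl,\qquad \prod_{l=1}^T|1-\omega^l|^{-1}\le C^T.
\end{equation}
Note also that $\Xi(z)=G(z/q)/G(z)$, where $G(z)=(1-u/z)^N(1-s/z)^{-x}$.

For $a=1,\dots,M$ in turn, we move the contour of $z_a$ to $\mathcal C_a$ through the exterior of that circle. There is no residue at infinity. A residue at $z_a=qz_b$ with $b>a$ integrates to zero, because $\Xi(z_b)\Xi(qz_b)$ is regular at $z_b=u$. This leaves three possibilities:
\begin{enumerate}
\item $z_a$ is {\em pinned} at a point $w_j$, $j\le a$, that has not been used before;
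\item $z_a$ is integrated over $\mathcal C_a$ and starts a {\em string};
\item $z_a=z_b/q$, where $z_b$ is the current end of a string.
\end{enumerate}
To see that the list is complete, note that after pinning $z_a=w_j$ the factors $f(w_j,z_b)$ and $f(z_a,z_b)^{-1}$ cancel for all $b>a$. After taking $z_a=z_b/q$, the zero of $f(z_a,\cdot)^{-1}$ removes the pole at $z_b/q$ for later variables. All the poles listed are simple.

If every variable is pinned, then $z_a=w_a$ for all $a$, and the term equals $\mathcal F(w_1,\dots,w_M)$. For $r\ge1$ there are at most $(2r+2)^M\le C^{rM}$ terms with $r$ unpinned variables.

\smallskip\noindent{\bf Step 3.} We bound each term with $r\ge1$ by $C^{rM}e^{-cNr}$, where $C$ and $c$ do not depend on $\epsilon$. There are four kinds of factors.

{\em The factors $\Xi$.} For $|z|\ge\sqrt{us}$ we have $|z-u|\le\sqrt{u/s}\,|z-s|$, with equality on the boundary circle. The product of $\Xi$ along a string telescopes, so it is at most $e^{C\delta N}$ with $C$ independent of $\delta$. Since $f(w,u)>f(w,s)$, we have $|\Xi(w_j)|\ge e^{c_0N}$ with $c_0>0$ independent of $\delta$. Exactly $r$ of the $w_j$ are unused. So for small $\delta$ these factors contribute at most $e^{-c_0Nr/2}$.

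{\em The factor $\mathcal F$.} Compared with Step 1, $\mathcal G$ is multiplied by two functions. The first is $\prod_a\frac{1-z/w_a}{1-z/w}$, which is bounded above and below on $\mathcal C_\pm$ by \eqref{dioph}. It leaves the trace norm bounded. The second is a rational function $R$ of degree at most $r$, with $|R|^{\pm1}\le C^r$ on $\mathcal C_\pm$. The kernel $(R(z)/R(z')-1)/(z'-z)$ has rank at most $r$. So $R$ changes the operator by one of rank at most $r$ and norm at most $C^r$, and $|\mathcal F|\le C^{r^2}$.

{\em Rational factors that involve an unpinned variable.} There are $O(rM)$ of these. By the choice of $r_1$ they are bounded, except for $f(z_a,z_b)^{-1}$ when $|z_a|$ is close to $q|z_b|$. For a given $b$ this happens for at most one $z_a$ in each other string. If the two strings start on $\mathcal C_i$ and $\mathcal C_j$, that factor is at most $CM/|i-j|$. The product over $j$ is at most $C^M$, so all of these factors together contribute at most $C^{rM}$.

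{\em Rational factors from pinning.} Say that $w_j$ {\em waits} at step $a\ge j$ if it is still unused after that step, and let $T_j$ be the number of such steps. At most $r$ points wait at any step, so $\sum_jT_j\le rM$. Pinning at $w_i$ produces a factor of at most $C^{r+1}\prod_j|w_i-w_j|^{-1}$, where $w_j$ runs over the waiting points. A pair $i<j$ appears at most once in these products, and only if $j-i\le T_i$. By \eqref{dioph}, the total is at most $C^{rM}$.

\smallskip\noindent{\bf Step 4.} Since $N>M/\epsilon$, the sum $\sum_{r\ge1}C^{rM}e^{-cNr}$ tends to zero for small $\epsilon$. Hence $\int g(h)\,d\mathbb Q\to F_{\rm GUE}(t)$ for every $t$. As $0\le g\le1$ and $t$ is arbitrary, the total mass of $\mathbb Q$ tends to $1$. By \eqref{minor}, $\PP-\mathbb Q\to0$ in total variation, and so $\E g(h)\to F_{\rm GUE}(t)$. Finally, $g(h)$ tends to $1$ as $h-m\to\infty$ and to $0$ as $h-m\to-\infty$. Since $F_{\rm GUE}$ is continuous, the theorem follows. \qed

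\end{document}
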